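\documentclass{amsart}

\usepackage{amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tp}[1]{{}^t\!#1}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Tr}{tr}
\renewcommand{\theenumi}{\roman{enumi}}

\numberwithin{equation}{section}

\title{Quartic approximation to extremal numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the exponents of Diophantine approximation in degree four of Roy's extremal numbers. The basic examples of such numbers are the continued fractions whose partial quotients form the Fibonacci word. Their exponents were known in degrees two and three. It is shown that every extremal number satisfies $w_4=w_4^*=4+\sqrt5$, $\widehat w_4=\widehat w_4^*=2+\sqrt5$, $\lambda_4=(3-\sqrt5)/2$, and $\widehat\lambda_4=2/(3+2\sqrt5)$. In particular, the uniform exponents, which take the values given by Dirichlet's theorem in degree three, exceed these values in degree four. The results follow from a description of all five successive minima of the underlying convex bodies, up to bounded factors and at all scales. Multiples of the best quadratic approximations, which are sufficient in degree three, do not account for these minima. We obtain the missing polynomials from a cancellation between traces and fixed point polynomials of $2\times2$ matrices.
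\end{abstract}

\maketitle

\section{Introduction}

The approximation of a real number $\xi$ in degree $n$ is classically measured by six exponents $w_n$, $\widehat w_n$, $w_n^*$, $\widehat w_n^*$, $\lambda_n$, $\widehat\lambda_n$; see \cite{BL05,Bug16}. They refer to small values of integer polynomials at~$\xi$, to algebraic numbers close to~$\xi$, and to simultaneous rational approximations to $\xi,\ldots,\xi^n$. A hat indicates that the approximation is required at every scale. For almost all~$\xi$, the first four exponents are equal to~$n$ and the last two are equal to~$1/n$. They are rarely known for a given transcendental number as soon as $n\ge3$. Our purpose is to compute all of them for $n=4$ when $\xi$ is an extremal number.

Let $\gamma=(1+\sqrt5)/2$. Davenport and Schmidt~\cite{DS69} proved that $\widehat\lambda_2(\xi)\le1/\gamma$ unless $\xi$ is rational or quadratic. Roy~\cite{Roy04a} discovered that their result is optimal, and he called \emph{extremal} the numbers for which it is optimal up to a constant factor. An example is the continued fraction
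\[
\xi_{a,b}=[0;a,b,a,a,b,a,b,a,\ldots],
\]
where $a,b$ are distinct positive integers and the partial quotients form the fixed point of the substitution $a\mapsto ab$, $b\mapsto a$. The substitution gives a recurrence for the matrices of the palindromic prefixes of this word, and every extremal number comes with a recurrence of the same kind~\cite{Roy04b}.

In degree two, extremal numbers are well understood. They satisfy
\[
w_2=2+\sqrt5,\qquad \widehat w_2=\gamma^2,\qquad \lambda_2=1,\qquad \widehat\lambda_2=1/\gamma;
\]
see \cite{Roy04a,BL05}, and \cite{Roy26} for weighted approximation. In degree three, Schleischitz~\cite{Sch17} proved that
\begin{equation}\label{e:cubic}
w_3=2+\sqrt5,\qquad \widehat w_3=3,\qquad \lambda_3=1/\sqrt5,\qquad \widehat\lambda_3=1/3,
\end{equation}
and he extended his study to Sturmian continued fractions in~\cite{Sch18}. For $n=4$ he obtained partial results~\cite{Sch17}, which leave the values of the exponents undetermined. In higher degree, it is known that all $w_n$ are finite~\cite{AB10}, and Roy and Zelo~\cite{RZ11} studied measures of approximation involving polynomials of degree up to six for a particular class of extremal numbers.

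\subsection*{Main results}
Theorem~\ref{t:exp} gives the six exponents in degree four, which are the same for all extremal numbers. The picture differs from~\eqref{e:cubic} in two respects. First, the ordinary exponent jumps from $2+\sqrt5$ to $4+\sqrt5$, so that quartic numbers approximate $\xi$ much better than quadratic and cubic ones. Second, the uniform exponents no longer take their generic values.

These statements are deduced from Theorem~\ref{t:minima}, which gives all the successive minima that occur in the parametric geometry of numbers of Schmidt and Summerer~\cite{SS09}. As in the treatment of degree three in~\cite{Sch17}, we exhibit at each scale linearly independent polynomials that are as small as Minkowski's second theorem allows. In degree three, the multiples of Roy's quadratic polynomials are enough for this purpose. The new ingredient in degree four is a linear map from $2\times2$ matrices to quartic polynomials, defined in~\eqref{e:Phi}. It is a difference of two products. Both products are small at~$\xi$, and their main terms cancel when the matrix comes from a good simultaneous approximation to $\xi$ and~$\xi^2$; see Proposition~\ref{p:P}.

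\subsection*{Motivation}
One motivation is to obtain exact measures of approximation for explicit transcendental numbers. Our estimates lose only constant factors, and they give the optimal measure of approximation to $\xi_{a,b}$ by algebraic numbers of degree at most four (Corollary~\ref{c:measure}).

Another one comes from uniform approximation. The question whether $\widehat w_n(\xi)>n$ is possible for a transcendental~$\xi$ and some $n\ge3$ is listed as open in~\cite{Poe24}; see also \cite{KMW} for the related problem of singular vectors on curves. By~\eqref{e:cubic}, extremal numbers do not have this property for $n=3$. It follows from our results that they all have it for $n=4$, and that they even satisfy the stronger inequality $\widehat w_4^*(\xi)>4$. We do not determine the exponents in any degree $n\ge5$.

\section{Basic definitions and notation}

\subsection{Exponents of approximation}
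For a polynomial, a vector or a matrix, $\|\cdot\|$ denotes the largest absolute value of the coefficients. The \emph{height} $H(\beta)$ of an algebraic number~$\beta$ is the norm of its minimal polynomial over~$\mathbb Z$. We write $\mathbb R[T]_{\le n}$ and $\mathbb Z[T]_{\le n}$ for the real and the integer polynomials of degree at most~$n$.

Let $\xi$ be a transcendental real number. Consider the three systems
\begin{align*}
&\|P\|\le X, && |P(\xi)|\le X^{-w},\\
&H(\beta)\le X, && |\xi-\beta|\le H(\beta)^{-1}X^{-w},\\
&1\le y_0\le X, && \max_{1\le i\le n}|y_0\xi^i-y_i|\le X^{-w},
\end{align*}
whose unknowns are, respectively, a non-zero $P\in\mathbb Z[T]_{\le n}$, a real algebraic number~$\beta$ of degree at most~$n$, and $(y_0,\ldots,y_n)\in\mathbb Z^{n+1}$. The suprema of the numbers~$w$ for which these systems can be solved for arbitrarily large~$X$ are denoted by $w_n(\xi)$, $w_n^*(\xi)$, and $\lambda_n(\xi)$. Requiring a solution for all sufficiently large~$X$ gives the \emph{uniform exponents} $\widehat w_n(\xi)$, $\widehat w_n^*(\xi)$, and $\widehat\lambda_n(\xi)$. If $P$ is the minimal polynomial of~$\beta$ and $|\xi-\beta|\le1$, then
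\begin{equation}\label{e:star}
|P(\xi)|\ll H(\beta)\,|\xi-\beta|.
\end{equation}
Hence $w_n^*(\xi)\le w_n(\xi)$ and $\widehat w_n^*(\xi)\le\widehat w_n(\xi)$.

\subsection{Successive minima}
For $s\ge0$ and a non-zero $P\in\mathbb Z[T]_{\le4}$, set
\[
L(P,s)=\max\{\log\|P\|,\ s+\log|P(\xi)|\}.
\]
For $1\le i\le5$, let $L_i(s)$ be the least number~$m$ such that $L(P,s)\le m$ holds for $i$ linearly independent polynomials $P\in\mathbb Z[T]_{\le4}$. The functions $L_1\le\cdots\le L_5$ are $1$-Lipschitz. They are the logarithms of the successive minima of the convex body defined by $\|P\|\le1$ and $|P(\xi)|\le e^{-s}$, so Minkowski's second theorem gives
\begin{equation}\label{e:mink}
L_1(s)+\cdots+L_5(s)=s+O(1).
\end{equation}
We use the following formulas of Schmidt and Summerer~\cite{SS09}, written in the normalization of~\cite{Roy15}:
\begin{equation}\label{e:dict}
\begin{aligned}
\liminf_{s\to\infty}\frac{L_1(s)}s&=\frac1{1+w_4(\xi)},&\qquad
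\limsup_{s\to\infty}\frac{L_1(s)}s&=\frac1{1+\widehat w_4(\xi)},\\
\liminf_{s\to\infty}\frac{L_5(s)}s&=\frac{\widehat\lambda_4(\xi)}{1+\widehat\lambda_4(\xi)},&
\limsup_{s\to\infty}\frac{L_5(s)}s&=\frac{\lambda_4(\xi)}{1+\lambda_4(\xi)}.
\end{aligned}
\end{equation}

\subsection{Extremal numbers}\label{s:extremal}
A real number~$\xi$ is \emph{extremal} if it is neither rational nor quadratic and if there is $C>0$ such that
\[
|y_0|\le X,\qquad |y_0\xi-y_1|\le CX^{-1/\gamma},\qquad |y_0\xi^2-y_2|\le CX^{-1/\gamma}
\]
has a non-zero integer solution for each $X\ge1$. Extremal numbers are transcendental~\cite{Roy04a}. Our proofs rest on the following result of Roy; see \cite[Theorem~5.1]{Roy04a} and \cite[Section~4]{Roy04b}, or the summary in \cite[Section~3]{Roy11}.

\begin{proposition}[Roy]\label{p:roy}
Let $\xi$ be extremal. There are non-singular symmetric matrices $\bx_k\in\mathbb Z^{2\times2}$, whose norms $X_k=\|\bx_k\|$ tend to infinity, and a non-singular matrix $M\in\mathbb Z^{2\times2}$, which is neither symmetric nor skew-symmetric, with the following properties. Set $M_k=M$ for even~$k$ and $M_k=\tp M$ for odd~$k$. Then, for all sufficiently large~$k$,
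\[
X_{k+1}\asymp X_k^\gamma,\qquad \|(\xi,-1)\,\bx_k\|\asymp X_k^{-1},
\]
and $\bx_{k+1}$ is a non-zero rational multiple of $\bx_kM_k\bx_{k-1}$.
\end{proposition}

From now on, $\xi$ and these matrices are fixed, and implied constants depend only on them. Since $\log X_{k+1}=\gamma\log X_k+O(1)$, the sequence $\gamma^{-k}\log X_k$ converges to a limit~$c$ with error $O(\gamma^{-k})$. We have $c>0$ because $X_k\to\infty$. We set
\[
h_k=c\,\gamma^k\qquad(k\in\mathbb Z),
\]
so that $X_k\asymp e^{h_k}$ for large~$k$. The identities
\[
h_{k+1}=h_k+h_{k-1},\qquad h_k+h_{k+3}=2h_{k+2},\qquad h_{k+3}=3h_k+2h_{k-1}
\]
will be used without further comment, as well as $\gamma^3=2+\sqrt5$ and $2\gamma^2=3+\sqrt5$.

\section{Main results}

\subsection{Exponents and measures of approximation}
Our first result gives the six exponents.

\begin{theorem}\label{t:exp}
Each extremal number~$\xi$ satisfies
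\begin{align*}
w_4(\xi)=w_4^*(\xi)&=4+\sqrt5=6.236\ldots,&
\lambda_4(\xi)&=\frac{3-\sqrt5}2=0.381\ldots,\\
\widehat w_4(\xi)=\widehat w_4^*(\xi)&=2+\sqrt5=4.236\ldots,&
\widehat\lambda_4(\xi)&=\frac2{3+2\sqrt5}=0.267\ldots.
\end{align*}
\end{theorem}

The proof yields the following more precise statement.

\begin{corollary}\label{c:measure}
Let $\xi$ be extremal. There are constants $c_1,c_2>0$ with the following properties.
\begin{enumerate}
\itemsep1ex
\item\label{i:c1} We have $|P(\xi)|\ge c_1\|P\|^{-4-\sqrt5}$ for each non-zero $P\in\mathbb Z[T]_{\le4}$, and $|\xi-\beta|\ge c_1H(\beta)^{-5-\sqrt5}$ for each algebraic number~$\beta$ of degree at most four.
\item\label{i:c2} Infinitely many real algebraic numbers~$\beta$ of degree four satisfy $|\xi-\beta|\le c_2H(\beta)^{-5-\sqrt5}$.
\item\label{i:c3} For each sufficiently large~$X$, there is a real algebraic number~$\beta$ of degree at most four with $H(\beta)\le X$ and $|\xi-\beta|\le c_2H(\beta)^{-1}X^{-2-\sqrt5}$.
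\end{enumerate}
\end{corollary}

\subsection{The five successive minima}
Up to a bounded error, the map $(L_1,\ldots,L_5)$ commutes with multiplication by~$\gamma$. We describe it between $2h_{k+2}$ and $2h_{k+3}$. This interval is cut at the point $2h_{k+2}+2h_k=2h_{k+3}-2h_{k-1}$, and each of the two parts is subdivided geometrically.

\begin{theorem}\label{t:minima}
Let $\xi$ be extremal, and let $j<k$ be integers. Up to their order, and up to an error that is bounded independently of $j$, $k$, and~$u$, the numbers $L_1(s),\ldots,L_5(s)$ are as follows.
\begin{enumerate}
\itemsep1ex
\item\label{i:m1} If $s=2h_{k+2}+u$ with $2h_j\le u\le2h_{j+1}$, they are
\[
h_k,\qquad 2h_{k-1},\qquad h_k+h_{j-1},\qquad h_k+h_j,\qquad h_k+u-h_{j+1}.
\]
\item\label{i:m2} If $s=2h_{k+3}-u$ with $2h_{j-1}\le u\le2h_j$, they are
\[
h_{k+1}-u+h_j,\qquad h_{k+1}-h_{j-1},\qquad h_{k+1}-h_{j-2},\qquad h_{k+1},\qquad 2h_k.
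\]
\end{enumerate}
\end{theorem}

These intervals cover all $s>0$ except the points $2h_{k+2}$. At such a point, the five numbers tend from both sides to $h_k,h_k,h_k,h_k,2h_{k-1}$.

\section{Fixed point polynomials}\label{s:quad}

In this section, we collect the properties of the best quadratic approximations to~$\xi$. These polynomials and their main estimates are due to Roy~\cite{Roy04a,Roy04b}. We include the short proofs, since we need the polynomials in a specific matrix form.

Throughout Sections~\ref{s:quad} and~\ref{s:quart}, all indices are at least a sufficiently large constant~$k_0$.

\subsection{Algebraic properties}
With a real $2\times2$ matrix $A=(a_{il})$ we associate the polynomial
\[
q_A(T)=(T,-1)\,A\begin{pmatrix}1\\T\end{pmatrix}=a_{12}T^2+(a_{11}-a_{22})T-a_{21}.
\]
The matrix $A$ is determined by $q_A$ and $\Tr A$. We set
\[
W_k=\bx_kM_k,\qquad Q_k=q_{W_k}\in\mathbb Z[T]_{\le2}.
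\]
On the three-dimensional space of symmetric matrices, consider the linear form
\[
\Lambda_k(S)=(W_kS)_{12}-(W_kS)_{21}.
\]
It vanishes at~$S$ if and only if $W_kS$ is symmetric. Moreover, $Q_k(T)=\Lambda_k(\bv\,\tp\bv)$ for $\bv=\tp{(1,T)}$, i.e., $Q_k$ and $\Lambda_k$ have the same coefficients.

\begin{lemma}\label{l:alg}
We have
\begin{equation}\label{e:Lambda}
\Lambda_k(\bx_{k-1})=\Lambda_k(\bx_{k+1})=\Lambda_k(\bx_{k+2})=0,\qquad \Lambda_k(\bx_k)\ne0.
\end{equation}
The matrices $\bx_k,\bx_{k+1},\bx_{k+2}$ are linearly independent. The polynomials $Q_k,Q_{k+1},Q_{k+2}$ are linearly independent, and no two of them have a common complex root.
\end{lemma}

\begin{proof}
The matrix $W_k\bx_{k-1}$ is proportional to $\bx_{k+1}$. The matrix $W_k\bx_{k+1}$ is the transpose of $\bx_{k+1}M_{k+1}\bx_k$, hence it is a non-zero multiple of $\bx_{k+2}$. Therefore $W_k\bx_{k+2}$ is proportional to
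\[
W_k^2\bx_{k+1}=(\Tr W_k)\,W_k\bx_{k+1}-(\det W_k)\,\bx_{k+1}.
\]
All these matrices are thus symmetric. On the other hand, $W_k\bx_k=\bx_kM_k\bx_k$ is not symmetric, because $\bx_k$ is symmetric and invertible while $M_k$ is not symmetric. This proves~\eqref{e:Lambda}.

By \eqref{e:Lambda}, the matrix $(\Lambda_{k+i}(\bx_{k+l}))_{0\le i,l\le2}$ is triangular with non-zero diagonal, which gives the two statements on linear independence. It follows that the common kernel of $\Lambda_k$ and $\Lambda_{k+1}$ is spanned by $\bx_{k+2}$, and that of $\Lambda_k$ and $\Lambda_{k+2}$ by $\bx_{k+1}$, also over~$\mathbb C$. As these matrices are non-singular, neither kernel contains a matrix $\bv\,\tp\bv$ of rank one. Hence there are no common roots.
\end{proof}

\subsection{Estimates}
Let $\be=\tp{(1,\xi)}$ and $\br_k=(\xi,-1)\,\bx_k$, and let $a_k$ be the upper left entry of~$\bx_k$. Since $\bx_k$ is symmetric and $\|\br_k\|\asymp e^{-h_k}$, we have
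\begin{equation}\label{e:rankone}
\bx_k=a_k\,\be\,\tp\be+O(e^{-h_k}),\qquad |a_k|\asymp e^{h_k}.
\end{equation}
Error terms for matrices and polynomials always refer to the norm $\|\cdot\|$. Define
\[
\ell_k(T)=\tp\be\,M_k\begin{pmatrix}1\\T\end{pmatrix},\qquad \theta=\tp\be\,M\,\be .
\]
The polynomial $\ell_k$ depends only on the parity of~$k$. It has degree one, since $M$ is non-singular and $\xi$ is irrational. We have $\ell_k(\xi)=\theta$, and $\theta\ne0$ since $M$ is not skew-symmetric and $\xi$ is transcendental. Finally, $\ell_k-\ell_{k+1}$ is a non-zero multiple of $T-\xi$, since $M$ is not symmetric. Consequently,
\begin{equation}\label{e:distinct}
\text{$\xi$, the root of $\ell_k$, and the root of $\ell_{k+1}$ are three distinct real numbers.}
\end{equation}
From \eqref{e:rankone} we get, for all $j$ and $k$,
\begin{equation}\label{e:main}
\Tr(\bx_jM_k)=a_j\theta+O(e^{-h_j}),\qquad q_{\bx_jM_k}=a_j\,(T-\xi)\,\ell_k+O(e^{-h_j}).
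\end{equation}
For $j=k$, the second formula describes~$Q_k$. In particular, $Q_k$ has degree two and $\|Q_k\|\asymp e^{h_k}$.

\begin{lemma}\label{l:values}
We have $|Q_k(\xi)|\asymp e^{-h_{k+3}}$. If $j\not\equiv k\pmod2$, then $|q_{\bx_jM_k}(\xi)|\asymp e^{-h_j}$.
\end{lemma}

\begin{proof}
By \eqref{e:Lambda} and \eqref{e:rankone},
\[
|a_{k+2}\,Q_k(\xi)|=|\Lambda_k(a_{k+2}\,\be\,\tp\be-\bx_{k+2})|\ll e^{h_k-h_{k+2}},
\]
thus $|Q_k(\xi)|\ll e^{h_k-2h_{k+2}}=e^{-h_{k+3}}$. The determinant of the coefficients of $Q_k,Q_{k+1},Q_{k+2}$ is a non-zero integer by Lemma~\ref{l:alg}. It does not change when the constant coefficients are replaced by the values at~$\xi$. Therefore
\[
1\ll|Q_k(\xi)|\,e^{h_{k+3}}+e^{h_k+h_{k+2}-h_{k+4}}+e^{h_k+h_{k+1}-h_{k+5}}.
\]
The last two terms tend to zero, which gives the lower bound for $|Q_k(\xi)|$.

If $j\not\equiv k\pmod2$, then $q_{\bx_jM_k}(\xi)=\br_jM_{j+1}\be$. The vectors $M_j\be$ and $M_{j+1}\be$ are the coefficient vectors of $\ell_{j+1}$ and~$\ell_j$, so they are linearly independent by~\eqref{e:distinct}. Hence $|\br_jM_j\be|+|\br_jM_{j+1}\be|\asymp\|\br_j\|\asymp e^{-h_j}$. The first summand is $|Q_j(\xi)|=o(e^{-h_j})$, and the second assertion follows.
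\end{proof}

\section{A family of quartic polynomials}\label{s:quart}

We now introduce the polynomials that have no counterpart in degree three. We first estimate them, and then we prove the statements on linear independence that are needed in Section~\ref{s:minima}.

\subsection{Construction and estimates}
Let $\widetilde Q_k=q_{W_kW_{k-1}}\in\mathbb Z[T]_{\le2}$. Since $M_{k-1}=M_{k+1}$, the matrix $W_kW_{k-1}$ is a non-zero multiple of $W_{k+1}$, hence $\widetilde Q_k$ is a non-zero multiple of $Q_{k+1}$. We define a linear map $\Phi_k:\mathbb R^{2\times2}\to\mathbb R[T]_{\le4}$ by
\begin{equation}\label{e:Phi}
\Phi_k(A)=(\Tr A)\,Q_kQ_{k-1}-\widetilde Q_k\,q_A .
\end{equation}
It sends integer matrices to integer polynomials. With the non-symmetric matrix $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, we set
\[
P_{k,j}=\Phi_k(\bx_jM_k)\quad(j<k),\qquad R_k=\Phi_k(EM_k).
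\]

\begin{definition}
A polynomial $P$ has \emph{type} $(h;v)$ if $\|P\|\ll e^h$ and $|P(\xi)|\ll e^{-v}$, with constants that do not depend on the indices involved.
\end{definition}

\begin{proposition}\label{p:P}
The following assertions hold.
\begin{enumerate}
\itemsep1ex
\item\label{i:p1} $Q_kQ_j$ has type $(h_k+h_j;\,h_{k+3}+h_{j+3})$, and $R_k$ has type $(h_{k+1};\,h_{k+4})$.
\item\label{i:p2} For $j<k$, the polynomial $P_{k,j}$ has type $(h_{k+1}-h_j;\,h_{k+4}-h_j)$.
\item\label{i:p3} If moreover $j\not\equiv k\pmod2$, then $|P_{k,j}'(\xi)|\asymp\|P_{k,j}\|\asymp e^{h_{k+1}-h_j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{e:rankone}, we have $W_kW_{k-1}=a_ka_{k-1}\theta\,\be\,\tp\be\,M_{k-1}+O(e^{h_k-h_{k-1}})$. Together with \eqref{e:main}, this gives
\begin{equation}\label{e:two}
\begin{aligned}
\widetilde Q_k&=a_ka_{k-1}\,\theta\,(T-\xi)\,\ell_{k-1}+O(e^{h_k-h_{k-1}}),\\
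Q_kQ_{k-1}&=a_ka_{k-1}\,(T-\xi)^2\,\ell_k\,\ell_{k-1}+O(e^{h_k-h_{k-1}}).
\end{aligned}
\end{equation}
In particular, $\|\widetilde Q_k\|\asymp|\widetilde Q_k'(\xi)|\asymp e^{h_{k+1}}$. The constant $\widetilde Q_k/Q_{k+1}$ is therefore bounded, and Lemma~\ref{l:values} shows that both $\widetilde Q_k$ and $Q_kQ_{k-1}$ have type $(h_{k+1};h_{k+4})$. Hence
\begin{equation}\label{e:trivial}
\|\Phi_k(A)\|\ll\|A\|\,e^{h_{k+1}},\qquad|\Phi_k(A)(\xi)|\ll\|A\|\,e^{-h_{k+4}}.
\end{equation}
Assertion (\ref{i:p1}) follows from Lemma~\ref{l:values} and \eqref{e:trivial}, and so does the bound for $P_{k,j}(\xi)$ in~(\ref{i:p2}).

To bound $\|P_{k,j}\|$, let $A=\bx_jM_k$ and insert \eqref{e:main} and \eqref{e:two} in~\eqref{e:Phi}. The two products have the same main term, namely
\[
a_ja_ka_{k-1}\,\theta\,(T-\xi)^2\,\ell_k\,\ell_{k-1}.
\]
Only the error terms remain, so that
\[
\|P_{k,j}\|\ll e^{h_{k+1}-h_j}+e^{h_j+h_k-h_{k-1}}.
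\]
The first exponent exceeds the second one by $2h_{k-1}-2h_j\ge0$. This proves~(\ref{i:p2}).

For (\ref{i:p3}), write
\[
P_{k,j}'(\xi)=-\widetilde Q_k'(\xi)\,q_A(\xi)-\widetilde Q_k(\xi)\,q_A'(\xi)+(\Tr A)\,(Q_kQ_{k-1})'(\xi).
\]
By Lemma~\ref{l:values}, the absolute value of the first term is $\asymp e^{h_{k+1}-h_j}\ge e^{h_k}$. The other two terms are bounded, since $\|A\|\ll e^{h_j}$, $|\widetilde Q_k(\xi)|\ll e^{-h_{k+4}}$, and $|(Q_kQ_{k-1})'(\xi)|\ll e^{h_k-h_{k+2}}=e^{-h_{k+1}}$. Thus $e^{h_{k+1}-h_j}\ll|P'_{k,j}(\xi)|\ll\|P_{k,j}\|$, and we conclude by~(\ref{i:p2}).
\end{proof}

\begin{remark}
The cancellation is already visible for small indices. For $\xi_{1,2}=0.720484\ldots$, one can take $M=\left(\begin{smallmatrix}3&1\\2&1\end{smallmatrix}\right)$, $\bx_2=\left(\begin{smallmatrix}4&3\\3&2\end{smallmatrix}\right)$, $\bx_3=\left(\begin{smallmatrix}25&18\\18&13\end{smallmatrix}\right)$. Then
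\begin{align*}
P_{3,2}&=23\,(68T^2+44T-67)(7T^2+13T-13)-(991T^2+1844T-1843)(11T^2+7T-11)\\
&=47T^4+195T^3+303T^2-4T-240,
\end{align*}
whereas each of the two products has norm larger than $33000$.
\end{remark}

\subsection{Linear independence}
We need two kinds of bases of $\mathbb R[T]_{\le4}$. The first one is adapted to the image of~$\Phi_k$.

\begin{lemma}\label{l:ind1}
Let $j<k$ and $G\in\{Q_k^2,\,Q_{k-1}^2\}$. Then the polynomials $P_{k,j}$, $P_{k,j-1}$, $P_{k,j-2}$, $R_k$, $G$ are linearly independent.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:alg}, the quadratic polynomial $\widetilde Q_k$ is coprime to $Q_kQ_{k-1}$. So $\Phi_k(A)=0$ implies $\Tr A=0$, then $q_A=0$, and hence $A=0$. The matrices $\bx_j,\bx_{j-1},\bx_{j-2},E$ are linearly independent and $M_k$ is invertible. Therefore the first four polynomials form a basis of the image of~$\Phi_k$.

Suppose that $Q_k^2=\Phi_k(A)$. Then $Q_{k+1}$ divides $Q_k\,(Q_k-(\Tr A)\,Q_{k-1})$, hence it divides the second factor. This contradicts the linear independence of $Q_{k-1},Q_k,Q_{k+1}$. Exchanging $Q_k$ and $Q_{k-1}$, we see in the same way that $Q_{k-1}^2$ is not in the image of~$\Phi_k$.
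\end{proof}

The second kind of basis is adapted to the multiples of~$Q_k$.

\begin{lemma}\label{l:ind2}
For each~$j$, the polynomials $P_{k,k-1}$, $Q_{k-1}^2$, $Q_kQ_j$, $Q_kQ_{j-1}$, $Q_kQ_{j-2}$ are linearly independent.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:alg}, the last three polynomials form a basis of $Q_k\,\mathbb R[T]_{\le2}$. Set $P=P_{k,k-1}$, and let $\alpha,\alpha'$ be the roots of~$Q_k$. It is enough to show that
\begin{equation}\label{e:det}
P(\alpha)\,Q_{k-1}(\alpha')^2\ne P(\alpha')\,Q_{k-1}(\alpha)^2.
\end{equation}
By \eqref{e:main} and \eqref{e:distinct}, we can label the roots so that, as $k\to\infty$, $\alpha$ tends to~$\xi$ and the distance from $\alpha'$ to the root of~$\ell_k$ tends to zero. Then
\[
|\alpha-\xi|\asymp\frac{|Q_k(\xi)|}{\|Q_k\|}\asymp e^{-2h_{k+2}},\qquad|Q_{k-1}(\alpha')|\asymp e^{h_{k-1}}.
\]
Proposition~\ref{p:P} gives $|P'(\xi)|\asymp\|P\|\asymp e^{h_k}$ and $|P(\xi)|\ll e^{h_{k-1}-h_{k+4}}=o(e^{-h_{k+3}})$. Taylor expansion at~$\xi$ thus yields
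\[
|P(\alpha)|\asymp e^{h_k-2h_{k+2}}=e^{-h_{k+3}},\qquad|Q_{k-1}(\alpha)|\ll e^{-h_{k+2}}+e^{h_{k-1}-2h_{k+2}}\ll e^{-h_{k+2}}.
\]
Hence the absolute value of the left-hand side of \eqref{e:det} is $\asymp e^{2h_{k-1}-h_{k+3}}=e^{-3h_k}$. Since $|P(\alpha')|\ll e^{h_k}$, that of the right-hand side is $\ll e^{h_k-2h_{k+2}}=e^{-\gamma^3h_k}$. As $\gamma^3>3$, this proves \eqref{e:det} for large~$k$.
\end{proof}

\section{Successive minima}\label{s:minima}

In this section, we show that the bases of Lemmas~\ref{l:ind1} and~\ref{l:ind2} realize the successive minima.

\subsection{A criterion}
If $P$ has type $(h;v)$, then
\begin{equation}\label{e:type}
L(P,s)\le O(1)+\begin{cases}h&\text{if }s\le h+v,\\ s-v&\text{if }s\ge h+v.\end{cases}
\end{equation}
We call $h+v$ the \emph{turning point} of~$P$. For the types in Proposition~\ref{p:P}, the turning points are
\begin{equation}\label{e:turn}
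2h_{k+2}+2h_{j+2}\ \text{ for }Q_kQ_j,\qquad 2h_{k+3}-2h_j\ \text{ for }P_{k,j},\qquad 2h_{k+3}\ \text{ for }R_k.
\end{equation}
The following standard observation turns upper bounds into exact estimates.

\begin{lemma}\label{l:crit}
Let $G_1,\ldots,G_5\in\mathbb Z[T]_{\le4}$ be linearly independent. Assume that $L(G_i,s)\le m_i+O(1)$, where $m_1\le\cdots\le m_5$ and $m_1+\cdots+m_5=s$. Then $L_i(s)=m_i+O(1)$ for $1\le i\le5$.
\end{lemma}

\begin{proof}
The five differences $L_i(s)-m_i$ are bounded from above by the definition of~$L_i$, and their sum is bounded by~\eqref{e:mink}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:minima}}
In both cases the five listed numbers add up to~$s$. Indeed, their sum is $4h_k+2h_{k-1}+u=2h_{k+2}+u$ in case~(\ref{i:m1}), and it is $4h_{k+1}+2h_k-u=2h_{k+3}-u$ in case~(\ref{i:m2}).

We may assume that $k>j\ge k_0+2$. To see this, note that all quantities are bounded when $k\le k_0+2$. If $k>k_0+2>j$, then $u$ is bounded. Replacing $j$ by $k_0+2$, and $u$ by a value that is admissible for this index, changes $s$, the listed numbers, and the $L_i(s)$ by bounded amounts only.

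By Lemma~\ref{l:crit}, it remains to find five linearly independent polynomials for which the bounds in~\eqref{e:type} are the listed numbers. We distinguish three cases.

\smallskip\noindent
\emph{Case (\ref{i:m1}) with $j\le k-2$.} We take the polynomials
\[
P_{k,k-1},\quad Q_{k-1}^2,\quad Q_kQ_{j-1},\quad Q_kQ_j,\quad Q_kQ_{j-2},
\]
which are linearly independent by Lemma~\ref{l:ind2}. By \eqref{e:turn}, their turning points exceed $2h_{k+2}$ by $2h_k$, $2h_{k-1}$, $2h_{j+1}$, $2h_{j+2}$, and $2h_j$, respectively. So the first four turning points are at least~$s$, and the last one is at most~$s$. The bounds in \eqref{e:type} are
\[
h_k,\quad 2h_{k-1},\quad h_k+h_{j-1},\quad h_k+h_j,\quad s-h_{k+3}-h_{j+1}=h_k+u-h_{j+1}.
\]

\smallskip\noindent
\emph{Case (\ref{i:m1}) with $j=k-1$.} Now $4h_{k+1}\le s\le2h_{k+3}-2h_{k-1}$. We take
\[
P_{k,k-1},\quad P_{k,k-2},\quad P_{k,k-3},\quad R_k,\quad Q_{k-1}^2,
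\]
which are linearly independent by Lemma~\ref{l:ind1}. The first four turning points are at least $2h_{k+3}-2h_{k-1}$, and the last one is $4h_{k+1}$. The bounds are
\[
h_k,\quad h_{k+1}-h_{k-2}=2h_{k-1},\quad h_{k+1}-h_{k-3}=h_k+h_{k-2},\quad h_{k+1}=h_k+h_{k-1},\quad s-2h_{k+2}=u,
\]
and these are the listed numbers for $j=k-1$.

\smallskip\noindent
\emph{Case (\ref{i:m2}).} We take
\[
P_{k,j},\quad P_{k,j-1},\quad P_{k,j-2},\quad R_k,\quad Q_k^2,
\]
which are linearly independent by Lemma~\ref{l:ind1}. The first turning point is $2h_{k+3}-2h_j\le s$. The other four are at least $2h_{k+3}-2h_{j-1}\ge s$; that of $Q_k^2$ is $4h_{k+2}>2h_{k+3}$. The bounds are
\[
s-h_{k+4}+h_j=h_{k+1}-u+h_j,\quad h_{k+1}-h_{j-1},\quad h_{k+1}-h_{j-2},\quad h_{k+1},\quad 2h_k.
\]
This completes the proof. \qed

\section{The exponents in degree four}

We first read off four of the exponents from Theorem~\ref{t:minima}. The remaining two are then obtained from the roots of the polynomials~$P_{k,j}$.

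\subsection{The first and the last minimum}
Let $F_1(s)$ and $F_5(s)$ be the smallest and the largest of the five numbers in Theorem~\ref{t:minima}. These functions extend continuously to $(0,\infty)$ and satisfy $F_i(\gamma s)=\gamma F_i(s)$ and $L_i=F_i+O(1)$. Therefore, the lower and upper limits in \eqref{e:dict} are the minimum and the maximum of $F_i(s)/s$.

\begin{lemma}\label{l:F1}
The minimum of $F_1(s)/s$ is $1/(5+\sqrt5)$, and its maximum is $1/(3+\sqrt5)$.
\end{lemma}

\begin{proof}
In case (\ref{i:m1}) of Theorem~\ref{t:minima} we have $F_1(s)=h_k$, since $u\ge2h_j>h_{j+1}$. Here $s$ runs from $2h_{k+2}=(3+\sqrt5)h_k$ to $2h_{k+2}+2h_k=(5+\sqrt5)h_k$, so both values are attained and the quotient stays between them.

In case (\ref{i:m2}) we have $F_1(s)=h_{k+1}-\max\{u-h_j,h_{j-1}\}$, and
\[
\frac u{2\gamma^2}\le h_{j-1}\le\max\{u-h_j,h_{j-1}\}\le\frac u2.
\]
The left inequality gives $F_1(s)\le h_{k+1}-u/(2\gamma^2)=s/(3+\sqrt5)$. The right one gives
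\[
\frac{F_1(s)}s\ge\frac{h_{k+1}-u/2}{2h_{k+3}-u}.
\]
This fraction decreases with~$u$, and it equals $1/(5+\sqrt5)$ for the largest value $u=2h_{k-1}$.
\end{proof}

\begin{lemma}\label{l:F5}
The minimum of $F_5(s)/s$ is $2/(5+2\sqrt5)$, and its maximum is $1/(1+\gamma^2)$.
\end{lemma}

\begin{proof}
In case (\ref{i:m2}) of Theorem~\ref{t:minima} we have $F_5(s)=2h_k$. In case~(\ref{i:m1}), since $2h_{k-1}=h_k+h_{k-3}$,
\[
F_5(s)=h_k+\max\{h_{k-3},\,h_j,\,u-h_{j+1}\}.
\]
For $j\le k-4$ this is the constant $2h_{k-1}$. For $j\in\{k-3,k-2,k-1\}$, it equals $h_k+h_j$ when $u\le h_{j+2}$, and it increases with slope one to $h_k+h_{j+1}$ when $u$ runs from $h_{j+2}$ to $2h_{j+1}$. The quotient $F_5(s)/s$ increases on the intervals of slope one and decreases elsewhere. Its local minima and its local maxima are thus
\[
\frac{h_k+h_j}{2h_{k+2}+h_{j+2}}=\frac1{\gamma^2}\,\frac{h_k+h_j}{2h_k+h_j}\qquad\text{and}\qquad\frac{h_k+h_{j+1}}{2h_{k+2}+2h_{j+1}}\qquad(k-3\le j\le k-1),
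\]
respectively. Both expressions increase with~$j$. For $j=k-3$ the first one is $2/(2\gamma^3+1)=2/(5+2\sqrt5)$, and for $j=k-1$ the second one is $1/(1+\gamma^2)$.
\end{proof}

\subsection{Algebraic approximations}
The roots that we use are given by the following lemma.

\begin{lemma}\label{l:roots}
Let $k$ be large, $k_0\le j<k$, and $j\not\equiv k\pmod2$. Then $P_{k,j}$ has a real root $\beta_{k,j}$ with
\[
H(\beta_{k,j})\ll e^{h_{k+1}-h_j},\qquad H(\beta_{k,j})\,|\xi-\beta_{k,j}|\ll e^{h_j-h_{k+4}}.
\]
\end{lemma}

\begin{proof}
Write $P=P_{k,j}$. By Proposition~\ref{p:P}~(\ref{i:p3}), we have $|P'|\gg\|P\|$ on an interval around~$\xi$ that does not depend on $j$ and~$k$. As $|P(\xi)|/\|P\|$ tends to zero with growing~$k$, uniformly in~$j$, there is a real root $\beta$ with $|\xi-\beta|\ll|P(\xi)|/\|P\|$. Its minimal polynomial divides $P$ in $\mathbb Z[T]$, so $H(\beta)\ll\|P\|$ by Gelfond's inequality. The estimates now follow from Proposition~\ref{p:P}~(\ref{i:p2}).
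\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:measure}]
For (\ref{i:c1}), we may assume that $|P(\xi)|<1$. Let $s=\log\|P\|-\log|P(\xi)|$. By Theorem~\ref{t:minima} and Lemma~\ref{l:F1},
\[
\log\|P\|=L(P,s)\ge L_1(s)\ge\frac s{5+\sqrt5}-O(1),
\]
which is the first inequality. The second one follows by~\eqref{e:star}.

For (\ref{i:c2}), take $\beta=\beta_{k,k-1}$. Since $h_{k+4}-h_{k-1}=(4+\sqrt5)h_k$ and $H(\beta)\ll e^{h_k}$, Lemma~\ref{l:roots} gives $|\xi-\beta|\ll H(\beta)^{-5-\sqrt5}$. These numbers tend to~$\xi$, so there are infinitely many of them. Only finitely many have degree at most three, because $w_3^*(\xi)\le w_3(\xi)=2+\sqrt5$ by~\eqref{e:cubic}.

For (\ref{i:c3}), choose $C$ such that $\log H(\beta_{k,j})\le h_{k+1}-h_j+C$ in Lemma~\ref{l:roots}. Let $y=\log X-C$, and define $k$ by $h_k\le y<h_{k+1}$. Let $j\ge k_0$ be minimal with $j\not\equiv k\pmod2$ and $h_{k+1}-h_j\le y$. As $k-1$ satisfies these conditions, we have $j<k$, and $H(\beta_{k,j})\le X$. Moreover,
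\[
y\le h_{k+1}-h_{j-2}+O(1).
\]
This follows from the minimality of~$j$ if $j-2\ge k_0$, and from $y<h_{k+1}$ otherwise. Multiplying by~$\gamma^3$, we obtain
\[
\gamma^3y\le h_{k+4}-h_{j+1}+O(1)\le h_{k+4}-h_j+O(1).
\]
Hence $H(\beta_{k,j})\,|\xi-\beta_{k,j}|\ll X^{-\gamma^3}$ by Lemma~\ref{l:roots}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
By \eqref{e:dict} and Lemma~\ref{l:F1}, we have $w_4(\xi)=4+\sqrt5$ and $\widehat w_4(\xi)=2+\sqrt5$. By \eqref{e:dict} and Lemma~\ref{l:F5}, we have $\lambda_4(\xi)=\gamma^{-2}=(3-\sqrt5)/2$ and $\widehat\lambda_4(\xi)=2/(3+2\sqrt5)$. Finally, Corollary~\ref{c:measure}~(\ref{i:c2}) and~(\ref{i:c3}) give $w_4^*(\xi)\ge4+\sqrt5$ and $\widehat w_4^*(\xi)\ge2+\sqrt5$, and the reverse inequalities follow from~\eqref{e:star}.
\end{proof}

\end{document}
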